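\documentclass{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Homeo}{\textup{Homeo}^+}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbf{E}}

\title[A simple Kazhdan group acting on the line]
{A finitely presented simple Kazhdan group of homeomorphisms of the real line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We exhibit a finitely presented simple left orderable group with Kazhdan's Property $(\mathrm{T})$.
More strongly, each of its actions by affine isometries on a superreflexive Banach space has a fixed point.
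This settles the question of whether an infinite Kazhdan group can act faithfully on the line or on the circle.
The same construction embeds every countable left orderable group in a finitely generated simple left orderable group with this fixed point property.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the following problem.

\begin{question}\label{question}
Can an infinite discrete group with Kazhdan's Property $(\mathrm{T})$ act faithfully on the real line? Can it also be simple?
\end{question}

A countable group has Property $(\mathrm{T})$ exactly when all of its actions by affine isometries on Hilbert spaces have fixed points \cite{BHV}. It embeds in $\Homeo(\R)$ exactly when it is left orderable \cite{GOD}.
So the first half of the problem asks for a nontrivial left orderable Kazhdan group.
(It is Question $7.5$ in \cite{BHV} and Question $3$ in the list of Navas \cite{NavasICM}, whose Question $2$ is the version for the circle.)

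The first finitely generated simple left orderable groups are the groups $G_{\rho}$ of Hyde and Lodha \cite{HL}. They produced continuum many such groups, and asked whether some variation of their construction has Property $(\mathrm{T})$.
Their theorem has since been strengthened in several ways.
Matte Bon and Triestino \cite{MBT} attached such a group to every infinite minimal subshift.
Darbinyan and Steenbock \cite{DS} showed that every countable left orderable group embeds in one.
Hyde and Lodha \cite{HL2} later found finitely presented examples.
However, the groups $G_\rho$ and the groups of \cite{MBT} and \cite{HL2} do not have Property $(\mathrm{T})$, as is shown in the latter two papers.

There are also general obstructions.
Higher rank lattices are not left orderable \cite{Witte,DH}.
A Kazhdan group of $C^{r}$-diffeomorphisms of the circle is finite if $r>3/2$ \cite{NavasT}, and related restrictions hold when countably many singularities are allowed \cite{LMT}.
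On the positive side, Duchesne \cite{Duchesne} found an uncountable topological group with Property $(\mathrm{T})$ acting on the circle.
Among groups acting on the Cantor set, Sauer and Schesler \cite{SS} recently proved Property $(\mathrm{T})$ for the Brin--Thompson groups $nV$ with $n$ large, by a method different from ours.

Say that a group has \emph{the superreflexive fixed point property} if each of its actions by affine isometries on a superreflexive Banach space has a fixed point.
This covers all uniformly convex spaces, in particular Hilbert spaces and $L^p$ for $1<p<\infty$.

\begin{thm}\label{main}
There is an infinite, finitely presented, simple subgroup of $\Homeo(\R)$ with the superreflexive fixed point property, and hence with Property $(\mathrm{T})$.
This group also acts faithfully and minimally on the circle.
\end{thm}

The construction accepts additional generators. If we give up finite presentability, it yields the following.

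\begin{thm}\label{embedding}
Every countable left orderable group embeds in a finitely generated simple left orderable group with the superreflexive fixed point property.
\end{thm}

\begin{cor}\label{continuumcor}
Finitely generated simple left orderable groups with Property $(\mathrm{T})$ fall into continuum many isomorphism classes.
\end{cor}

We start from the Higman--Thompson group $F_4$ and close it under an endomorphism $D$ of $\Homeo([0,1])$, where $D(g)$ consists of a copy of $g$ next to a copy of $D(D(g))$.
The resulting group is finitely presented, and in it a product of many disjoint copies of a commutator can be written very economically.
With the help of expanders, we deduce that such products move points of a Banach space very little.
Uniform convexity then produces a fixed point.

Several ingredients are borrowed.
To pass from the interval to a simple group on the line, we use homeomorphisms commuting with a map that normalises the local group but does not belong to it.
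This idea, and the use of Brown's criterion in this setting, come from \cite{HL2} and from Belk's description of the groups there.
Our normalising map is an exotic automorphism of the kind found by Brin and Guzm\'an \cite{BG}.
Lemma \ref{compression} adapts the pseudorandom generator of Impagliazzo, Nisan and Wigderson \cite{INW}.
The encoding of a list of elements in a single element, in Section \ref{proofsection}, goes back to B.~H. Neumann and H. Neumann \cite{NN}.

We do not know whether the two theorems can be merged.

\begin{question}
Does every finitely generated left orderable group with solvable word problem embed in a finitely presented simple left orderable group, with or without Property $(\mathrm{T})$?
\end{question}

\section{Preliminaries}

Groups act on the right. We write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}h^{-1}gh$, and $H'$ is the derived subgroup of $H$.
A homeomorphism is \emph{supported in} a set if it fixes every point outside that set.
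Let $H\leq\Homeo([0,1])$.
For an open interval $U$, we denote by $H(U)$ the group of elements of $H$ supported in some compact subset of $U$, and we put $H_c=H((0,1))$.
We denote by $H[a,b]$ the group of elements supported in $[a,b]$.

Points of $\Z[\frac14]$ are called \emph{$4$-adic}. The \emph{class} of $k/4^m$ is $k \bmod 3$.
A \emph{$4$-adic map} is an increasing continuous map made of finitely many pieces $p\mapsto 4^kp+r$, where $r$ and the breakpoints are $4$-adic.
Let $F=F_4$ be the group of $4$-adic homeomorphisms of $[0,1]$.
We use the following standard facts (see \cite{Brown87} and \cite[Section 3]{HL2}).
\begin{enumerate}
\item[(F1)] $F$ is finitely presented and preserves classes. For $4$-adic $a<b$ we have $F[a,b]\cong F$.
\item[(F2)] Two intervals with $4$-adic endpoints are related by a $4$-adic homeomorphism if and only if their lengths have the same class.
\end{enumerate}
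Filling in gaps with (F2) gives the following.
\begin{enumerate}
\item[(F3)] Let $U\subseteq(0,1)$ be an open interval, and let $C\subset U$ be a finite union of $4$-adic points and closed intervals with $4$-adic endpoints. Every class preserving $4$-adic map $C\to U$ extends to an element of $F(U)$. In particular, $F(U)$ moves any compact subset of $U$ into any nonempty open subset of $U$.
\end{enumerate}

For a finite word $w$ in the letters $0,1,2,3$, the \emph{cell} $[w]$ is the closed interval of numbers having a base $4$ expansion that begins with $w$.
Let $\alpha_w:[0,1]\to[w]$ be the increasing affine bijection.
We call $w$ and $[w]$ \emph{marked} if the digit sum of $w$ is divisible by $3$, that is, if $\alpha_w$ preserves classes.
An \emph{antichain} is a set of words none of which is a prefix of another.
The endpoints of a marked cell have classes $0$ and $1$, so the cells of an antichain of marked words are pairwise disjoint.
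A \emph{chart} is a class preserving $4$-adic map $[0,1]\to(0,1)$.

We turn to Banach spaces. By a theorem of Pisier \cite{Pisier}, a superreflexive space has an equivalent norm such that, for some $q\geq2$ and $c>0$,
\begin{equation}\label{convex}
\Big\|\frac{x+y}{2}\Big\|^q+c\|x-y\|^q\leq\frac{\|x\|^q+\|y\|^q}{2}\qquad\text{for all }x,y.
\end{equation}
Suppose a group acts by affine isometries of the original norm, with linear part $\pi$.
Then $\sup_g\|x\cdot\pi(g)\|$ is an equivalent invariant norm, and it satisfies \eqref{convex} with a smaller $c$ (compare \cite{BFGM}).
So it is enough to find fixed points in spaces satisfying \eqref{convex}.

We also need the following two theorems. The symbol $\E$ denotes the uniform average.

\begin{thm}[Oppenheim \cite{Oppenheim}]\label{expander}
For each uniformly convex Banach space $X$ there is $\gamma>0$ such that, for all $m\geq 2$ and all $f:\textup{SL}_3(\Z/m\Z)\to X$,
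$$\E_{v,v'}\|f(v)-f(v')\|^2\leq\gamma\,\E_{v,\sigma}\|f(v\sigma)-f(v)\|^2.$$
Here $\sigma$ runs over the twelve elementary matrices $e_{ij}(\pm1)$.
\end{thm}

Property $(\mathrm{T})$ alone requires only the classical case where $X$ is a Hilbert space.

\begin{thm}[Brown \cite{Brown84}]\label{brown}
Let a group act on a simply connected simplicial complex with finitely many orbits of simplices of dimension at most $2$.
If vertex stabilisers are finitely presented and edge stabilisers are finitely generated, then the group is finitely presented.
\end{thm}

\section{The construction}

Let $g\in\Homeo([0,1])$ and let $\beta:[0,1]\to[0,1]$ be an increasing embedding.
We denote by $\theta_\beta(g)$ the homeomorphism equal to $\beta^{-1}g\beta$ on the image of $\beta$ and to the identity elsewhere.
We abbreviate $\theta_{\alpha_w}$ to $\theta_w$, so that $\theta_v(\theta_w(g))=\theta_{vw}(g)$.

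\begin{defn}
Consider the marked words $I=12$ and $J=21$.
Let $\mathcal{P}$ be the smallest set of words that contains $I$, and contains $Jvw$ whenever it contains $v$ and $w$.
For $g\in\Homeo([0,1])$ put
$$D(g)=\prod_{w\in\mathcal{P}}\theta_w(g).$$
For a finite set $Y$ of homeomorphisms supported in a compact subset of $(0,1)$, put
$$\Gamma_Y=\langle F,\,Y,\,D(F),\,D(Y)\rangle.$$
\end{defn}

Start a counter at $1$, subtract $1$ on reading $I$, and add $1$ on reading $J$.
Then $\mathcal{P}$ consists of the words in $I,J$ for which the counter first vanishes at the end.
So $\mathcal{P}$ is an infinite antichain, and $D$ is an endomorphism of $\Homeo([0,1])$.
Each $D(g)$ is supported in $C_0=[\frac6{16},\frac{10}{16}]$, and
\begin{equation}\label{recursion}
D(g)=\theta_I(g)\,\theta_J(D^2(g)).
\end{equation}

\begin{lem}\label{closure}
The group $\Gamma_Y$ is finitely generated. It is mapped into itself by $D$, by $\theta_w$ for each marked $w$, and by $\theta_\beta$ for each chart $\beta$.
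\end{lem}

\begin{proof}
Finite generation is clear.
Given a marked word $w$ and a compact set $C\subset(0,1)$, (F3) provides $f\in F_c$ that agrees with $\alpha_w$ on $C$. Then
\begin{equation}\label{inner}
\theta_w(g)=g^f\qquad\text{for all $g$ supported in $C$.}
\end{equation}
As $\theta_w(F)\leq F$, this shows that $\theta_w(\Gamma_Y)\leq\Gamma_Y$.
By (F3), $\theta_\beta$ is $\theta_I$ followed by conjugation by an element of $F$.
Finally, by \eqref{inner} and \eqref{recursion}, a fixed element of $F$ conjugates $D^2(g)$ to $\theta_I(g)^{-1}D(g)$ for every $g$.
So $D^2(F)$ and $D^2(Y)$ lie in $\Gamma_Y$.
\end{proof}

\begin{lem}\label{companion}
Let $L=\Gamma_Y$, and let $C$ be a compact interval in an open interval $U\subseteq(0,1)$.
\begin{enumerate}
\item If $g\in L$ is supported in $C$, then some $\tilde g\in L(U)'$ agrees with $g$ on $C$. If $g\in F$, we can take $\tilde g\in F(U)'$.
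\item The group $L(U)'$ is perfect.
\item The elements of $L$ supported in $C$ lie in a finitely generated subgroup of $L(U)$. Their commutators lie in a finitely generated subgroup of $L(U)'$.
\end{enumerate}
In particular, \textup{(F3)} holds with $F(U)'$ in place of $F(U)$.
\end{lem}

\begin{proof}
Given $g_1,\dots,g_m\in L$ supported in $C$, choose $f_i\in F(U)$ such that the intervals $C,Cf_1,\dots,Cf_m$ are disjoint.
Put $\tilde g_i=[g_i^{-1},f_i]=g_i(g_i^{-1})^{f_i}$.
A word with all exponent sums zero takes the same value on the $\tilde g_i$ as on the $g_i$.
This proves (1) and (2).

For (3), take a chart $\beta$ with image in $U$ that is the identity on $C$.
Elements of $L$ supported in $C$ are fixed by $\theta_\beta$, so they lie in the finitely generated group $\theta_\beta(L)\leq L(U)$.
Now apply the previous paragraph to generators of $\theta_\beta(L)$, with the image of $\beta$ in place of $C$.
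\end{proof}

Next we build a homeomorphism that normalises $\Gamma_Y$.
A \emph{block} is an interval $[w1]\cup[w2]$, where $w$ is a word in the letters $0,3$.
The blocks are disjoint, their union is dense in $[0,1]$, and they are ordered like $\mathbf{Q}$.
So each order preserving permutation of the blocks is induced by a unique homeomorphism that is affine on every block.
We call these homeomorphisms \emph{block maps}.
They commute with all values of the endomorphism
$$\Delta(g)=\prod_{w\in\{0,3\}^*}\theta_{w1}(g)\,\theta_{w2}(g).$$

Let $\xi\in F$ send the cells $00,01,02,03,1,2,3$ affinely onto the cells $0,1,2,30,31,32,33$, in this order.
It is a block map, and it moves every point of $(0,1)$ to the right.
The element $\nu=\theta_0(\xi)$ is also a block map.
The elements $\Delta^n(\nu)$ commute with each other, and values of $\Delta^n$ move points by at most $4^{-n}$.
So the partial products of
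$$\delta=\nu\,\Delta(\nu)\,\Delta^2(\nu)\cdots$$
converge uniformly, as do their inverses.
Hence $\delta$ is a homeomorphism, and $\delta=\nu\Delta(\delta)=\Delta(\delta)\nu$. We put $z=\delta\xi$.

\emph{From now on $Y$ is a finite, possibly empty, set of block maps supported in $[30]$, and $L=\Gamma_Y$.}

\begin{lem}\label{twist}
The homeomorphism $z$ has the following properties.
\begin{enumerate}
\item It normalises $F$ and $L$, and preserves the set of $4$-adic points of each class.
\item It moves every point of $(0,1)$ to the right.
\item For $k\neq0$, $z^k$ does not agree with an element of $L$ on any open interval.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $i\in\{1,2\}$ we have $\alpha_i\delta=\delta\alpha_i$.
For $i\in\{0,3\}$ we have $\alpha_i\Delta(\delta)=\Delta(\delta)\alpha_i$, and so $\alpha_i\delta=\delta\,\nu^{-1}\alpha_i\nu$.
Thus for every word $v$, the map $\delta^{-1}\alpha_v\delta$ is $4$-adic and shifts classes as $\alpha_v$ does.
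Evaluating at $0$ shows that $\delta$ sends $4$-adic points to $4$-adic points of the same class.
An element of $F$ consists of finitely many pieces $\alpha_v^{-1}\alpha_w$, so $F^\delta\leq F$.
The same argument applies to $\delta^{-1}=\nu^{-1}\Delta(\delta^{-1})$, so $F^\delta=F$.

The words of $\mathcal{P}$ use only the letters $1,2$, so $D(g)^\delta=D(g^\delta)$ for all $g$.
The elements of $Y$ commute with $\nu$ and $\Delta(\delta)$, hence with $\delta$.
So $L^\delta=L$. Since $\xi\in F$, this proves (1).

(2) No factor of $\delta$ moves a point to the left, and $\xi$ moves every point of $(0,1)$ to the right.

(3) The homeomorphisms that are locally affine on a dense open set form a group.
It contains $F$ and $Y$ and is invariant under $D$, so it contains $L$.
As $z^k\in\delta^kF$, it suffices to show that $\delta^k$ is not affine on any interval.
Every interval contains a cell $[v]$ with $v$ ending in $1$ or $2$.
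For such $v$, repeated use of $\delta^k=\Delta(\delta^k)\nu^k$ gives a word $v'$ with $\alpha_v\delta^k=\delta^k\alpha_{v'}$.
If $\delta^k$ were affine on $[v]$, it would therefore be affine on $[0,1]$, and hence trivial.
But it permutes the blocks as $\nu^k$ does, which is nontrivially.
\end{proof}

The quotient $\T=(0,1)/\langle z\rangle$ is a circle.
An open interval $U\subset(0,1)$ is \emph{short} if $U\cap Uz=\emptyset$.
An \emph{arc} is the image in $\T$ of a short interval.

\begin{defn}\label{group}
For a short interval $U$ and $g\in L(U)$, put $\hat g=\prod_{n\in\Z}g^{z^n}$.
If $O$ is the image of $U$ in $\T$, put $G_O=\{\hat g\mid g\in L(U)\}$. By Lemma \ref{twist}, this group depends only on $O$. Define
$$G=\langle G_O\mid O\text{ an arc}\rangle,\qquad Q=Q_Y=\langle G_O'\mid O\text{ an arc}\rangle.$$
\end{defn}

These are groups of orientation preserving homeomorphisms of $(0,1)\cong\R$. The group of Theorem \ref{main} is $Q_\emptyset$.

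Each $g\in G$ commutes with $z$, and agrees with an element of $L$ on any given compact subset of $(0,1)$.
It follows that $(G_O)^g=G_{Og}$, so $Q$ is normal in $G$.
An element of $G$ that acts trivially on $\T$ is a power of $z$.
So by Lemma \ref{twist}(3), $G$ acts faithfully on $\T$.

\begin{prop}\label{simple}
The group $Q$ has the following properties.
\begin{enumerate}
\item It moves any proper compact subset of $\T$ into any arc. In particular, it acts minimally on $\T$.
\item If $O_1,O_2$ are arcs covering $\T$, then $Q=\langle S_1\cup S_2\rangle$ for some finite sets $S_i\subset G_{O_i}'$.
\item It is simple.
\item The quotient $G/Q$ is finitely generated abelian, and each $G_O$ maps onto it.
\end{enumerate}
\end{prop}

\begin{proof}
Let $O_1,O_2$ be arcs covering $\T$, and let $H=\langle G_{O_1}',G_{O_2}'\rangle$.
Let $C$ be a proper compact subset of $\T$.
By (F3) and Lemma \ref{companion}, an element of $G_{O_1}'$ moves $\T\setminus C$ so that it meets $O_2$.
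An element of $G_{O_2}'$ then expands it to contain the compact set $\T\setminus O_1\subset O_2$.
So $H$ moves $C$ into $O_1$. Any arc can serve as $O_1$, which proves (1).

It follows that $H$ contains every $G_O'$, so $H=Q$.
Applying this to slightly smaller arcs, and using Lemma \ref{companion}(3), gives (2).

For (3) we use the classical double commutator argument.
Let $N$ be a normal subgroup of $Q$ and let $1\neq g\in N$. Choose an arc $O$ disjoint from $Og$.
For $h_1,h_2\in G_O'$ we have $[h_1,h_2]=[[g,h_1],h_2]\in N$.
Since $G_O'$ is perfect, it lies in $N$. By (1), $N=Q$.

For (4), an element of $G_O$ is congruent modulo $Q$ to its conjugates under $G_O$, and hence to an element supported over any prescribed subarc of $O$.
So the generators of $G$ commute modulo $Q$.
By (1), each $G_O$ maps onto $G/Q$.
By Lemma \ref{companion}(3), for small $O$ the group $G_O$ lies in a finitely generated subgroup of $G$.
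\end{proof}

\section{The core of the proof of the fixed point property}

Here we deduce the fixed point property from Proposition \ref{mainprop}, whose proof occupies Section \ref{proofsection}.
Throughout, $X$ is a Banach space satisfying \eqref{convex}.
For a finite subset $S$ of a group and an element $a$ of that group, put
$$B_N(S,a)=S^{a}S^{a^2}\cdots S^{a^N}.$$

\begin{lem}\label{radius}
Let $S\ni1$ be a finite set of affine isometries of $X$, let $a$ be an affine isometry, and let $x\in X$.
Suppose that $\|xg-x\|\leq R$ for all $g\in B_N(S,a)$.
Then there is $y\in X$ with
$$\|y-x\|\leq R+\max_{1\leq n\leq N}\|xa^n-x\|,\qquad \max_{s\in S}\|ys-y\|\leq 2R\,(2cN)^{-1/q}.$$
\end{lem}

\begin{proof}
Write $B_n=B_n(S,a)$ and $B_0=\{1\}$. Put $\rho_n(y)=\max_{g\in B_n}\|xg-y\|^q$. By \eqref{convex},
$$\rho_n\Big(\frac{y+y'}2\Big)+c\|y-y'\|^q\leq\frac{\rho_n(y)+\rho_n(y')}2 .$$
So minimising sequences are Cauchy, and $\rho_n$ attains its minimum $m_n$ at a point $y_n$. The same inequality gives
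$$\rho_n(y)\geq m_n+2c\|y-y_n\|^q\qquad\text{for all }y.$$

Since $0=m_0\leq\dots\leq m_N\leq R^q$, there is $n\geq 1$ with $m_n-m_{n-1}\leq R^q/N$.
For $s\in S^{a^n}$ we have $B_{n-1}s\subseteq B_n$, so $\rho_{n-1}(y_ns^{-1})\leq m_n$. Hence
$$\|y_ns^{-1}-y_{n-1}\|\leq R\,(2cN)^{-1/q}.$$
This includes the case $s=1$, so $S^{a^n}$ moves $y_n$ by at most twice this amount.
Also $\|y_n-x\|\leq R$, because $1\in B_n$. Take $y=y_na^{-n}$.
\end{proof}

We shall measure displacement against a generating set of $Q$ that depends on a parameter $M\in\N$.
To keep all constants independent of $M$, we work with sequences.
Let $u=(u_M)_{M\in\N}$ be a sequence of elements of $F$ supported in $C_0$.
Regard $L$ as the group of constant sequences in $L^{\N}$, let $D$ and $\theta_\beta$ act termwise, and put
$$K=\langle L,u,D(u)\rangle\leq L^{\N}.$$
A sequence is supported in a set if all of its terms are.
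The elements of $F$ and the charts used in Lemmas \ref{closure} and \ref{companion} depend only on supports. So both lemmas hold for $K$, with the same proofs.
We write $K_c'$ for $(K_c)'$. The terms of any element of $K_c'$ lie in $L_c'$.

Suppose we are given functions $d_M:X\to[0,\infty)$ for $M\in\N$.
For an isometry $g$ of $X$, let $\ell_M(g)$ be the least constant such that
$$\|xg-x\|\leq\ell_M(g)\,d_M(x)\qquad\text{for all }x\in X,$$
or $\infty$ if there is none. For a sequence $g=(g_M)$ of isometries, put
$$\ell(g)=\limsup_{M\to\infty}\ell_M(g_M).$$
Then $\ell(gh)\leq\ell(g)+\ell(h)$ and $\ell(g^{-1})=\ell(g)$.
We call a finitely generated group of sequences \emph{slow} if the maximum of $\ell$ on its ball of radius $n$ is $O(\log n)$.
This does not depend on the generating set. It passes to finitely generated subgroups, and it is preserved under conjugation by an element on which $\ell$ is finite.

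\begin{prop}\label{mainprop}
The sequence $u$ can be chosen so that the following holds.
Let $L_c'$ act on $X$ by affine isometries, and let the functions $d_M$ be such that $\ell$ is finite on $K_c'$.
Then every finitely generated subgroup of $K_c'$ is slow.
\end{prop}

\begin{thm}\label{fixedpoint}
The group $Q$ has the superreflexive fixed point property.
\end{thm}

\begin{proof}
Let $Q$ act on $X$ by affine isometries.
Choose arcs $O_1,O_2$ covering $\T$, whose closures $C_1,C_2$ lie in arcs $O_1^+,O_2^+$ that are not dense in $\T$.
Lift $O_1\subset O_1^+$ to intervals $U_1\subset U_1^+$.
Let $\beta$ be a chart that is the identity on $U_1^+$ and has image in a short interval.
Then $\psi(g)=\widehat{\theta_\beta(g)}$ defines an embedding $\psi:L\to G$, and $\psi(g)=\hat g$ for $g\in L(U_1^+)$.
We let $L_c'$ act on $X$ through $\psi$.

\emph{The generating sets.}
By Lemma \ref{companion}, the group $K_c'$ is generated by $F_c'$ together with a finite set $\Sigma\subset K(U_1)'$.
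Indeed, $F_c'$ conjugates any finitely many elements of $K_c$ to elements supported in a fixed compact subinterval of $U_1$.
Take $S_1,S_2$ as in Proposition \ref{simple}(2), and put
$$S_1^*=S_1\cup\psi(\Sigma),\qquad S=S_1^*\cup S_2\cup\{1\}\subset Q^{\N}.$$
Define $d_M(x)=\max_{s\in S}\|xs_M-x\|$.
Then $\ell$ is bounded by word length in $S$, so it is finite on $Q$ and on $K_c'$.
By Proposition \ref{mainprop}, all finitely generated subgroups of $\psi(K_c')$ are slow.

\emph{Two slow subgroups.}
The nonempty open set $\T\setminus C_1$ lies in $O_2^+$.
So there is $a\in G_{O_2^+}'$, of the form $\hat f$ with $f\in F$, that expands this set to contain $C_2$. Thus
$$C_1a\subseteq\T\setminus C_2\subseteq C_1 .$$
The element $a$ fixes the points of $U_1$ that lie over $\T\setminus O_2^+$, so it maps $\overline{U_1}$ into itself.
Since $z$ normalises $F$, it agrees near $\overline{U_1}$ with an element of $F$.
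By (F3) and Lemma \ref{companion}, it agrees on $U_1$ with some $f_1\in F(U_1^+)'$.
Put $b=\psi(f_1)$. Then
$$s^{a^n}=s^{b^n}\qquad\text{for all }s\in S_1^*\text{ and }n\geq0 .$$
The group $\langle S_1^*,b\rangle$ lies in $\psi(K_c')$, so it is slow.
By Proposition \ref{simple}(1), the group $\langle S_2,a\rangle$ is conjugate in $Q$ to a subgroup of $G_{O_1}'\leq\psi(L_c')$. So it is slow as well.

\emph{Halving the displacement.}
For $n>m$ the sets $C_1a^n$ and $C_2a^m$ are disjoint, so $(S_1^*)^{a^n}$ commutes with $S_2^{a^m}$.
In an element of $B_N(S,a)$ we can therefore move all the factors that come from $S_1^*$ to the left.
This writes the element as $g_1g_2$, where $g_1\in\langle S_1^*,b\rangle$ and $g_2\in\langle S_2,a\rangle$ have word length at most $N(2N+1)$.
Hence there is a constant $A$ such that $\ell<A\log N$ on $B_N(S,a)$ for all $N\geq2$.

Fix $N\geq 2$ with $2A(2cN)^{-1/q}\log N\leq\frac12$.
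Then fix $M$ such that $\ell_M(g_M)\leq A\log N$ for each of the finitely many $g\in B_N(S,a)$.
By Lemma \ref{radius}, there is a constant $A_1$ such that for every $x\in X$ there is $y\in X$ with
$$d_M(y)\leq\tfrac12d_M(x),\qquad\|y-x\|\leq A_1d_M(x).$$
Iterating gives a Cauchy sequence, at whose limit $d_M$ vanishes.
This point is fixed by $S_1\cup S_2$, and hence by $Q$.
\end{proof}

\section{Proof of Proposition \ref{mainprop}}\label{proofsection}

We first show that the displacements of a long range of powers of an isometry are controlled by very few of them.

\begin{lem}\label{compression}
For $k\geq1$ there are integers $N_k\geq2^{2^k}$ and sets $\Omega_k\subseteq\{0,\dots,N_k\}$, with $|\Omega_k|\leq2^{16k^3}$, that have the following property.
If $X$ is uniformly convex and $k$ is large enough in terms of $X$, then for every affine isometry $\tau$ of $X$ and every $x\in X$,
$$\max_{0\leq i\leq N_k}\|x\tau^i-x\|\leq6\max_{i\in\Omega_k}\|x\tau^i-x\|.$$
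\end{lem}

\begin{proof}
The group $V_n=\textup{SL}_3(\Z/2^n\Z)$ has order $168\cdot256^{n-1}$.
Let $\mathcal{S}$ be the list of length $256$ made of the twelve elementary matrices and $244$ copies of the identity.
For $f:V_n\to X$ put $Tf(v)=\E_{\sigma\in\mathcal{S}}f(v\sigma)$, and write $\|f\|_2^2=\E_v\|f(v)\|^2$.

Suppose $f$ has mean zero.
By Jensen's inequality and Theorem \ref{expander}, some elementary matrix $\sigma$ has $\|f(\cdot\,\sigma)-f\|_2\geq\gamma^{-1/2}\|f\|_2$.
The space $\ell^2(X)$ is uniformly convex \cite{Day}, and both $f$ and $f(\cdot\,\sigma)$ occur in the average $Tf$.
So $\|Tf\|_2\leq r\|f\|_2$, for some $r<1$ depending only on $X$.

Fix $k$, and put $m=k^2$, $W_j=V_{1+jm}$ and $n_j=168^{2^j}$.
We define maps $\omega_j:W_j\to\{0,\dots,n_j-1\}$ recursively. Let $\omega_0$ be a bijection.
Identify $W_{j+1}$ with $W_j\times\mathcal{S}^m$, which has the same size, and put
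$$\omega_{j+1}(v,\sigma_1,\dots,\sigma_m)=\omega_j(v)+n_j\,\omega_j(v\sigma_1\cdots\sigma_m).$$
Define affine $1$-Lipschitz maps and a diameter by
$$P_j(\tau)=\E_{v\in W_j}\tau^{\omega_j(v)},\qquad A_j(\tau)=\E_{0\leq i<n_j}\tau^i,\qquad R_j(\tau,x)=\max_{0\leq i<n_j}\|x\tau^i-x\|.$$

{\bf Claim}: For all $\tau$ and $x$, we have $\|xP_j(\tau)-xA_j(\tau)\|\leq(2^j-1)r^mR_j(\tau,x)$.

{\bf Proof}: This is clear for $j=0$. Assume it for $j$, and write $n=n_j$ and $R=R_{j+1}(\tau,x)$.
The function $f(v)=x\tau^{n\omega_j(v)}$ on $W_j$ is everywhere within $R$ of its mean $xP_j(\tau^n)$.
Since $\tau$ is affine,
$$xP_{j+1}(\tau)=\E_v\,\big(T^mf(v)\big)\tau^{\omega_j(v)}.$$
This point is therefore within $r^mR$ of $xP_j(\tau^n)P_j(\tau)$.
By induction, replacing $P_j(\tau^n)$ by $A_j(\tau^n)$ costs at most $(2^j-1)r^mR$.
Next replacing $P_j(\tau)$ by $A_j(\tau)$ costs at most the same, by the inductive hypothesis at the points $x\tau^{ni}$.
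Since $A_j(\tau^n)A_j(\tau)=A_{j+1}(\tau)$, the claim follows.

Put $N_k=n_k$ and $\Omega_k=\omega_k(W_k)\cup\{N_k\}$. These do not depend on $X$, and they have the stated sizes.
Let $R$ and $\mu$ be the maxima on the left and on the right in the statement, and let $y=xA_k(\tau)$.
For large $k$ we have $2^kr^{k^2}\leq\frac14$, and then the claim gives $\|y-x\|\leq\mu+R/4$.
For $0\leq i\leq N_k$,
$$\|y\tau^i-y\|=\frac1{N_k}\Big\|\sum_{0\leq l<i}(x\tau^{N_k+l}-x\tau^l)\Big\|\leq\mu .$$
Hence $R\leq2(\mu+R/4)+\mu$, that is, $R\leq6\mu$.
\end{proof}

We now choose $u$. Let $w=JI$ and $V=(\frac14,\frac34)$, so that $C_0\subset V$.
Fix $t\in F(V)$ that agrees with $\alpha_w$ on $C_0$.
Then $t^i$ agrees with $\alpha_{w^i}$ on $C_0$ for all $i\geq0$.
The interval $[I]t$ lies to the right of $[I]$, so the intervals $[I]t^i$ for $i\in\Z$ are pairwise disjoint.

Fix $\kappa\in F_c'$ such that $V$ and $V\kappa$ are disjoint.
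Fix a compact interval $C\subset(0,1)$ that contains $V$ and in which $\kappa$ is supported, and fix $\eta\in F_c'$ with $C\eta\subset[I]$.
For $h\in F(V)$ put
$$\bar h=[h^{-1},\kappa]=h\,(h^{-1})^\kappa\in F_c'.$$
This element is supported in $C$ and agrees with $h$ on $V$. Also $\overline{t^i}=\bar t^{\,i}$.

The marked cells $[w^iI]$ and $[w^iJJ]$, for $i\geq0$, are pairwise disjoint, and those of the first family lie to the left of those of the second.
Let $E$ be a finite set of positive integers.
By (F3), we can choose $h_E,h_E'\in F(V)$ such that:
\begin{enumerate}
\item Both elements map the cells $[w^iI]$ with $i<|E|$ affinely onto the cells $[w^nI]$ with $n\in E$.
\item The images of $\bigcup_{i<|E|}[w^iJJ]$ under $h_E$ and under $h_E'$ are disjoint.
\end{enumerate}

Form a list $h_0,h_1,\dots$ of elements of $F(V)$ as follows.
Its even terms are the powers $t^i$, with $i$ running through $\Omega_1$, then $\Omega_2$, and so on.
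Its odd terms are the elements $h_E,h_E'$, in order of increasing $\max E$.
So $t^i$ with $i\in\Omega_k$ occurs with index at most $2^{18k^3}$. For $E\subseteq\{1,\dots,N\}$, the elements $h_E,h_E'$ occur with index at most $2^{N+3}$.
Define
$$u_M=\prod_{j=0}^M(h_j^{-1})^{\eta t^j}.$$
This is an element of $F$ supported in $C_0$.

\begin{proof}[Proof of Proposition \ref{mainprop}]
Put $\varphi(n)=\max_{0\leq i\leq n}\ell(\bar t^{\,i})$.

\emph{Step 1: there is a constant $A$ such that $\ell(\bar h_j)\leq4\varphi(j)+A$ for all $j$.}
By Lemma \ref{companion}, some $\tilde u\in K_c'$ agrees with $u$ on $C$.
For $M\geq j$, the $M$-th term of $\bar t^{\,j}\tilde u\,\bar t^{\,-j}$ preserves $[I]$ and agrees there with $(h_j^{-1})^\eta$.
The element $\kappa^\eta$ is supported in $[I]$. So the identity
$$[\,\bar t^{\,j}\tilde u\,\bar t^{\,-j},\kappa^\eta\,]=[h_j^{-1},\kappa]^\eta=(\bar h_j)^\eta$$
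holds in all but finitely many terms. This gives the estimate.

\emph{Step 2: $\varphi(2^m)=O(\log m)$.}
Apply Lemma \ref{compression} to $\bar t$ at every point of $X$.
It gives $\varphi(N_k)\leq6\max_{i\in\Omega_k}\ell(\bar t^{\,i})$ for large $k$.
By Step 1, the nondecreasing function $\lambda(m)=\varphi(2^m)$ then satisfies
$$\lambda(2^k)\leq24\,\lambda(18k^3)+6A .$$
Choose $k_1$ such that for all $k\geq k_1$ this inequality holds, and also
$$18k^3\leq2^{k-1},\qquad 24\log_2(18k^3)+1\leq k-1.$$
Choose $A_1\geq6A$ such that $\lambda(m)\leq A_1\log_2m$ for $2\leq m\leq2^{k_1}$.
If $2^{k-1}<m\leq2^k$ with $k>k_1$, induction on $m$ gives
$$\lambda(m)\leq24A_1\log_2(18k^3)+A_1\leq A_1\log_2m.$$

\emph{Step 3: disjoint copies of a commutator.}
Let $s,s'\in K$. For $E\subseteq\{1,\dots,N\}$ put
$$[s,s']_E=\prod_{n\in E}\theta_{w^nI}([s,s']).$$
We show that $\ell([s,s']_E)=O(\log N)$, uniformly in $E$.

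Two applications of \eqref{recursion} give $D(s)=\theta_I(s)\,\theta_{JJ}(D^3(s))\,D(s)^t$. Hence
$$\Pi_m(s):=D(s)\big(D(s)^{t^m}\big)^{-1}=\prod_{0\leq i<m}\theta_{w^iI}(s)\,\theta_{w^iJJ}(D^3(s)).$$
The middle expression is unchanged if we replace $t$ by $\bar t$, and $D(s)$ by an element of $K_c'$ that agrees with it on $C$.
So $\Pi_m(s)\in K_c'$ and $\ell(\Pi_m(s))\leq2\varphi(m)+O(1)$.

Let $m=|E|$. By the choice of $h_E$ and $h_E'$,
$$[s,s']_E=\big[\,\Pi_m(s)^{\bar h_E},\ \Pi_m(s')^{\bar h_E'}\,\big].$$
By Steps 1 and 2, the value of $\ell$ on this element is $O(1+\varphi(2^{N+3}))=O(\log N)$.

\emph{Step 4: conclusion.}
A finitely generated subgroup of $K_c'$ lies in the group generated by finitely many commutators $[s,s']$, with $s,s'\in K_c$.
By \eqref{inner} and Lemma \ref{companion}, $\theta_I$ acts on this group as conjugation by an element of $F_c'$.
So it is enough to show that $\langle S\rangle$ is slow, where $S$ consists of $1$ and finitely many elements $\theta_I([s,s'])$.

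Each element of $B_N(S,\bar t)$ is a product of at most $|S|$ elements of the form $[s,s']_E$, with $E\subseteq\{1,\dots,N\}$.
By Steps 2 and 3, there is a constant $A_2$ such that, for all $N\geq 2$, we have $\ell<A_2\log N$ on $B_N(S,\bar t)$ and on $\bar t,\dots,\bar t^{\,N}$.
Fix $N$, and let $M$ be large.
Lemma \ref{radius} gives, for each $x\in X$, a point $y$ with
$$\|y-x\|\leq2A_2(\log N)\,d_M(x),\qquad\max_{s\in S}\|ys_M-y\|\leq\frac{2A_2\log N}{(2cN)^{1/q}}\,d_M(x).$$
So every $g\in\langle S\rangle$ of word length at most $n$ satisfies
$$\ell(g)\leq4A_2\log N+\frac{2nA_2\log N}{(2cN)^{1/q}} .$$
Taking $N=\lceil n^q\rceil$ shows that $\langle S\rangle$ is slow.
\end{proof}

\section{Finite presentability}

In this section $Y=\emptyset$, and we write $\Gamma=\Gamma_\emptyset=\langle F,D(F)\rangle$.
We first show that $\Gamma$ has no relations beyond the evident ones.

\begin{defn}\label{operator}
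An \emph{operator group} is a group $H\geq F$ with endomorphisms $D$ and $\theta_w$, for $w$ marked, such that the following hold for all $g,h\in H$.
\begin{enumerate}
\item[(R1)] $\theta_\emptyset=id$ and $\theta_v\circ\theta_w=\theta_{vw}$, and $\theta_w$ has its usual meaning on $F$.
\item[(R2)] $\theta_v(g)^f=\theta_w(g)$ whenever $f\in F$ maps $[v]$ affinely onto $[w]$.
\item[(R3)] $[\theta_v(g),\theta_w(h)]=1$ whenever neither of $v,w$ is a prefix of the other.
\item[(R4)] $D(g)=\theta_I(g)\,\theta_J(D^2(g))$.
\end{enumerate}
We also require that no proper subgroup containing $F$ is invariant under all of these endomorphisms.
\end{defn}

The group $\Gamma$ is an operator group.
In any operator group $H$, let $\mathcal{N}$ be the smallest subset that contains
\begin{equation}\label{normalform}
f\prod_{v\in A}\theta_v(D(g_v))
\end{equation}
whenever $f\in F$, $A$ is a finite and possibly empty antichain of marked words, and all $g_v\in\mathcal{N}$.
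The \emph{rank} of an element of $\mathcal{N}$ is the least depth of nesting needed to obtain it.
So each element of $\mathcal N$ has an expression \eqref{normalform} in which the $g_v$ have smaller rank.

\begin{lem}\label{normal}
We have $\mathcal{N}=H$. Moreover, for each $m$, every element has an expression \eqref{normalform} in which all words of $A$ have length at least $m$.
\end{lem}

\begin{proof}
Clearly $F\mathcal{N}\subseteq\mathcal{N}$ and $D(\mathcal{N})\subseteq\mathcal{N}$.
By (R1) and (R3), $\prod_{v\in A}\theta_v(h_v)\in\mathcal{N}$ for any finite marked antichain $A$ and any $h_v\in\mathcal{N}$.
For $l\geq1$, (R4) allows us to \emph{split} a factor:
$$\theta_w(D^l(g))=\theta_{wI}(D^{l-1}(g))\,\theta_{wJ}(D^{l+1}(g)).$$

We first prove the second statement for elements of $\mathcal{N}$, by induction on rank.
Split the factors of \eqref{normalform} until each is either $\theta_w(D^l(g_v))$ with $l\geq1$ and $|w|\geq m$, or $\theta_w(g_v)$.
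Then apply the inductive hypothesis to the factors of the second kind.

Call $g\in H$ \emph{absorbed} if $\mathcal{N}g\subseteq\mathcal{N}$. Absorbed elements form a monoid contained in $\mathcal{N}$.
We establish three closure properties. In each, $h$ denotes an element \eqref{normalform}.

(a) \emph{Every $f'\in F$ is absorbed.}
Take the words of $A$ so long that $f'$ maps each of their cells affinely onto a cell. Then move $f'$ to the left by (R2).

(b) \emph{If $g$ is absorbed, then so is $\theta_w(g)$.}
Take the words of $A$ longer than $w$.
The factors with $v$ extending $w$ combine to $\theta_w(h_1)$, with $h_1\in\mathcal{N}$.
Since $h_1g\in\mathcal{N}$, we get $h\theta_w(g)\in\mathcal{N}$.

(c) \emph{If $g$ is absorbed, then so is $D(g)$.}
We show by induction on the rank of $h$ that $hD^k(g)\in\mathcal{N}$ for all $k\geq0$.
Take an expression for $h$ in which the $g_v$ have smaller rank.
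Starting from $D^k(g)$, split any factor $\theta_w(D^l(g))$ for which $l\geq1$ and $w$ is a proper prefix of a word of $A$.
The process ends with
$$D^k(g)=\prod_{w\in A_1}\theta_w(D^{l_w}(g))\prod_{w\in A_2}\theta_w(g),$$
where $A_1\sqcup A_2$ is an antichain and all $l_w\geq1$.

No word produced along the way has a word of $A$ as a proper prefix.
Indeed, a word $w$ that we split has no prefix in $A$, and the intermediate words $w1$ and $w2$ are not marked.
So $A\cup A_1$ is an antichain.
For $v\in A\cap A_1$, the two factors at $v$ multiply to $\theta_v(D(g_vD^{l_v-1}(g)))$, and $g_vD^{l_v-1}(g)\in\mathcal{N}$ by induction.
Hence $h$ times the first product lies in $\mathcal{N}$. The second product is absorbed by (b). This proves (c).

The elements $g$ such that $g$ and $g^{-1}$ are both absorbed form a subgroup.
It contains $F$ and is invariant under the endomorphisms, so it is $H$.
\end{proof}

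\begin{cor}\label{faithful}
Let $H$ be an operator group. Let $\pi:H\to\Gamma$ be a homomorphism that is the identity on $F$ and commutes with $D$ and all $\theta_w$. Then $\pi$ is injective.
\end{cor}

\begin{proof}
Suppose that \eqref{normalform} lies in the kernel. Then $\prod_v\theta_v(D(\pi(g_v)))=f^{-1}$ in $\Gamma$.
If some $\pi(g_v)$ were nontrivial, the set of points moved by the left side would have infinitely many components. This is impossible for an element of $F$.
So every $g_v$ lies in the kernel, and is trivial by induction on rank. Then $f=1$ as well.
\end{proof}

\begin{prop}\label{gammafp}
The group $\Gamma$ is finitely presented.
\end{prop}

\begin{proof}
Let $S_F$ be a finite generating set of $F$, and let $\Phi$ be the free group on $S=S_F\sqcup D(S_F)$.
Let $N_\Gamma$ be the kernel of $\Phi\to\Gamma$.
Put $\mathcal{W}=\{\emptyset,0,3,I\}$.
Lift $\theta_0,\theta_3,\theta_I,D$ to endomorphisms of $\Phi$, with $D$ sending each $s\in S_F$ to the generator $D(s)$.
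Call this set of four lifts $\mathcal{E}$.

{\bf Claim}: There is a finite set $\mathcal{R}$ such that $N_\Gamma$ is the smallest $\mathcal{E}$-invariant normal subgroup of $\Phi$ containing $\mathcal{R}$.

{\bf Proof}: For each marked word $w$, there is a unique $w^\circ\in\mathcal{W}$ whose cell contains the same endpoints of $[0,1]$ as $[w]$.
By (F2) we can fix $f_w\in F$ mapping $[w^\circ]$ affinely onto $[w]$, with $f_w=1$ for $w\in\mathcal{W}$.
We use $\theta_w(g)$ as an abbreviation for $\theta_{w^\circ}(g)^{f_w}$.
Let $\mathcal{R}$ consist of the following relations of $\Gamma$, in which $s,s'$ run over $S$.
\begin{enumerate}
\item A finite set of defining relations of $F$, and expressions for the elements $\theta_w(f)$ as words in $S_F$, for $w\in\mathcal{W}$ and $f\in S_F$.
\item $[\theta_w(s),f]=1$, for $w\in\mathcal{W}$ and $f$ in a finite generating set of the pointwise stabiliser of $[w]$ in $F$. Such a set exists by (F1).
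\item $\theta_v(\theta_w(s))=\theta_{vw}(s)$, for $v,w\in\mathcal{W}$.
\item $[\theta_v(s),\theta_w(s')]=1$, for $(v,w)\in\{0,I\}\times\{J,3\}$.
\item $D(s)=\theta_I(s)\,\theta_J(D^2(s))$.
\end{enumerate}
Let $H$ be the quotient of $\Phi$ by the smallest $\mathcal{E}$-invariant normal subgroup containing $\mathcal{R}$.
It maps onto $\Gamma$ and contains $F$, and $D$ and all the $\theta_w$ are endomorphisms of it.

If $f$ maps $[v]$ affinely onto $[w]$, then $v^\circ=w^\circ$, and $f_vff_w^{-1}$ fixes $[w^\circ]$ pointwise. So (2) gives (R2).
By (1), (3) and (R2),
$$\theta_v(\theta_w(g))=\theta_{v^\circ w^\circ}(g)^{\theta_{v^\circ}(f_w)f_v}=\theta_{vw}(g),$$
which together with (1) gives (R1).
Any two disjoint marked cells are carried affinely onto one of the pairs in (4) by an element of $F$. This gives (R3).
Both sides of (R4) are now homomorphisms, so (R4) follows from (5).
Thus $H$ is an operator group, and the claim follows from Corollary \ref{faithful}.

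\smallskip
Consider the finite set $\mathcal{B}=\{\theta_w,\ D\circ\theta_w\mid w\in\mathcal{W}\}$ of endomorphisms of $\Phi$.
In $\Gamma$, up to conjugation by fixed elements, $\theta_w\circ\theta_v$ equals $\theta_{(wv)^\circ}$, and $\theta_w\circ D$ equals $D$ by \eqref{inner}.
In the same sense, $D\circ\theta_w\circ D$ equals $D^2$, and hence equals $\theta_J\circ D^2$.
So for each $b\in\mathcal{B}$ and $e\in\mathcal{E}$, there is $k\in\Phi$ for which one of the following holds in $\Gamma$, for all $g,g'\in\Phi$.
\begin{enumerate}
\item[(i)] $b(e(g))^k=b'(g)$, for a fixed $b'\in\mathcal{B}$.
\item[(ii)] $D(g)=\theta_I(g)\,b(e(g))^k$ and $[\theta_I(g),b(e(g'))^k]=1$.
\end{enumerate}
Let $N_0\leq N_\Gamma$ be the normal closure of these relations for $g,g'\in S$, together with the elements $b(r)$ for $b\in\mathcal{B}$ and $r\in\mathcal{R}$.
This is a finite list.

Modulo $N_0$, the commutation in (ii) holds for all $g,g'\in\Phi$. The remaining identities are then identities between homomorphisms, so they too hold for all $g\in\Phi$.
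Hence the normal subgroup
$$N=\{g\in\Phi\mid b(g)\in N_0\text{ for all }b\in\mathcal{B}\}$$
is $\mathcal{E}$-invariant. It contains $\mathcal{R}$, so $N_\Gamma\leq N$.
Since $id\in\mathcal{B}$, we also have $N\leq N_0$. Therefore $N_\Gamma=N_0$.
\end{proof}

\begin{lem}\label{cutting}
The group $\Gamma$ preserves the set of $4$-adic points of each class. Moreover, let $a<b$ be $4$-adic points of $(0,1)$.
\begin{enumerate}
\item If $g\in\Gamma$ fixes $a$ and $b$, then it agrees on $[a,b]$ with an element of $\Gamma[a,b]$, and near $b$ with an element of $F$.
\item If $a$ has class $0$ and $b$ has class $1$, then $\Gamma[a,b]\cong\Gamma$.
\item If $b\leq az$ and $g\in\Gamma[a,b]$, then $\hat g=\prod_{n\in\Z}g^{z^n}$ lies in $G$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $g\in\Gamma$ in the form \eqref{normalform}, with cells so small that neither $a$ nor $b$ is interior to any of them.
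The factors $\theta_v(D(g_v))$ are then trivial near $a$ and $b$.
So $ag^{-1}=af^{-1}$, which gives the first assertion.
Part (1) follows by restricting $f$ to $[a,b]$ and discarding the cells outside $[a,b]$.
It also follows that $\Gamma[a,b]$ is generated by $F[a,b]$ and the groups $\theta_v(D(\Gamma))$, where the marked cells $[v]\subset[a,b]$ can be taken as small as we like.

In (2), take a chart $\beta$ onto $[a,b]$. All of these generators lie in $\theta_\beta(\Gamma)$, so $\Gamma[a,b]=\theta_\beta(\Gamma)$.
For (3), note that $F[a,b]$ is generated by $F((a,b))$ together with elements supported near $a$ or near $b$.
So $\Gamma[a,b]$ is generated by elements that are compactly supported in short intervals.
\end{proof}

Let $\chi:G\to G/Q$ be the quotient map.
For $g$ as in Lemma \ref{cutting}(3), we write $\chi(g)$ for $\chi(\hat g)$.
By Proposition \ref{simple}(4), $G/Q$ is finitely generated abelian, and $\chi(\Gamma(U))=G/Q$ for every short interval $U$.

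\begin{lem}\label{kernel}
Let $a<b\leq az$ be $4$-adic points of $(0,1)$ of class $0$.
Then the groups $Z_{a,b}=\Gamma[a,b]\cap\ker\chi$ and $\Gamma[a,b]$ are finitely presented.
\end{lem}

\begin{proof}
Choose $\tau\in F[a,b]$ with left slope $\frac14$ at $b$.
Choose a point $p\in(a,b)$ of class $1$ such that $\tau$ is affine on $[p,b]$.
Multiplying $\tau$ on the left by an element of $\Gamma((a,p))$, we can arrange that $\chi(\tau)=0$ without changing $\tau$ on $[p,b]$.

Choose finitely many elements of $\Gamma((p,p\tau))$ that have disjoint supports and whose images generate $G/Q$.
They generate an abelian group $B$. Put
$$H=(\Gamma[a,p]\times B)\cap\ker\chi .$$
This group maps onto $\Gamma[a,p]\cong\Gamma$ with finitely generated abelian kernel, so it is finitely presented.

We have $H\leq\Gamma[a,p\tau]\cap\ker\chi\leq H^\tau$.
Since $p\tau^n\to b$, the union of the groups $H^{\tau^n}$ consists of the elements of $Z_{a,b}$ that are trivial near $b$.
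By Lemma \ref{cutting}(1), $Z_{a,b}$ is the semidirect product of this union with $\langle\tau\rangle$.
So it is an ascending HNN extension of $H$, and is finitely presented.
Finally, $\Gamma[a,b]/Z_{a,b}\cong G/Q$ is finitely presented, and hence so is $\Gamma[a,b]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The group $Q=Q_\emptyset$ is a nontrivial subgroup of $\Homeo(\R)$, so it is infinite.
By Proposition \ref{simple} and Theorem \ref{fixedpoint}, it remains only to show that it is finitely presented.

Let $P\subset\T$ be the image of the set of $4$-adic points of $(0,1)$ of class $0$.
The group $Q$ acts on the contractible complex whose simplices are all the nonempty finite subsets of $P$.
Any finite subset can be moved into a fixed arc.
By (F3) and Lemma \ref{companion}, it follows that $Q$ is transitive on the simplices of each dimension.

Let $p\in(0,1)$ lie over a vertex.
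An element $g\in Q$ that fixes this vertex satisfies $pg=pz^k$ for some $k$, and $g\mapsto k$ is a homomorphism to $\Z$.
By Lemma \ref{cutting}, restriction to $[p,pz]$ identifies its kernel with $Z_{p,pz}$.
So vertex stabilisers are finitely presented.

Now let $p<p'<pz$ lie over the ends of an edge.
The stabiliser of the edge has a subgroup of index at most $2$ that fixes both ends.
As before, this subgroup maps to $\Z$, with kernel
$$(\Gamma[p,p']\times\Gamma[p',pz])\cap\ker\chi .$$
The latter group maps onto $\Gamma[p',pz]$ with kernel $Z_{p,p'}$.
So edge stabilisers are finitely generated, and Theorem \ref{brown} applies.
\end{proof}

\section{Embeddings and continuum many isomorphism types}

\begin{proof}[Proof of Theorem \ref{embedding}]
By \cite[Theorem 1]{DS}, every countable left orderable group embeds in a finitely generated simple left orderable group $\Lambda$.
We use only that $\Lambda$ is finitely generated, left orderable and perfect.

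The lexicographically ordered set $\Lambda\times\mathbf{Q}$ is isomorphic to $\mathbf{Q}$, and $\Lambda$ acts faithfully on it, preserving the order.
So we can realise $\Lambda$ as a group of block maps.
Then $\theta_{30}(\Lambda)$ is a group of block maps supported in $[30]$. Let $Y$ be a finite generating set for it.

By Proposition \ref{simple} and Theorem \ref{fixedpoint}, $Q_Y$ is a finitely generated simple subgroup of $\Homeo(\R)$ with the superreflexive fixed point property.
The embedding $\psi:\Gamma_Y\to G$ from the proof of Theorem \ref{fixedpoint} sends $\theta_{30}(\Lambda)$ into $Q_Y$, because $\Lambda$ is perfect and $G/Q_Y$ is abelian.
\end{proof}

\begin{proof}[Proof of Corollary \ref{continuumcor}]
There are continuum many finitely generated left orderable groups up to isomorphism \cite{HL}, and by Theorem \ref{embedding} each of them embeds in some $Q_Y$.
A single group $Q_Y$ has only countably many finitely generated subgroups.
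So the groups $Q_Y$ represent continuum many isomorphism classes.
\end{proof}

\end{document}
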